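\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[left=2cm,right=2cm,top=3cm,bottom=3cm]{geometry}
\usepackage{mdframed}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newcommand{\vr}{\varrho}
\newcommand{\vu}{{\bf u}}
\newcommand{\vb}{{\bf b}}
\newcommand{\vv}{{\bf v}}
\newcommand{\vw}{{\bf w}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\cof}{\operatorname{cof}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Td}{\mathbb{T}^d}
\newcommand{\bo}{\bar\omega}
\newcommand{\sk}{\mathsf{k}}
\newcommand{\sr}{\mathsf{r}}
\newcommand{\sn}{\mathsf{n}}
\newcommand{\sq}{\mathsf{q}}
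\newcommand{\sv}{\mathsf{v}}
\newcommand{\cC}{\mathsf{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}

\title{On ``wild'' initial data and the failure of the vanishing viscosity limit for the barotropic Euler system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that vanishing viscosity does not select a solution of the barotropic Euler system in two and three dimensions. For an $L^q$-dense set of initial data, the solutions of the compressible Navier--Stokes system have a continuum of accumulation points as the viscosity tends to zero, on every short time interval. There is no force, and the data do not depend on the viscosity. The limits we construct are continuous entropy solutions without vacuum.
\end{abstract}

\section{Introduction}

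The entropy inequality does not make the multidimensional Euler system well posed, see De Lellis and Sz\'ekelyhidi \cite{DS} and Chiodaroli, De Lellis and Kreml \cite{CDK}. Chiodaroli and Feireisl \cite{CF} proved the density of \emph{wild} data, which have infinitely many entropy solutions on every short time interval. These solutions come from convex integration. One may therefore hope that uniqueness returns if only limits of viscous flows are admitted, as in the one-dimensional theory of Bianchini and Bressan \cite{BB}. We show that this fails in several dimensions, again for a dense set of data.

\subsection{Euler and Navier--Stokes systems}

On the flat torus $\Td$, $d=2,3$, we consider
\begin{equation}\label{NS}
\partial_t\vr+\Div(\vr\vu)=0,\qquad
\partial_t(\vr\vu)+\Div(\vr\vu\otimes\vu)+\nabla p(\vr)=\nu\Div\mathbb S(\nabla\vu),
\end{equation}
where $\mathbb S(\nabla\vu)=\nabla\vu+\nabla^t\vu+(\varsigma-\frac2d)\Div\vu\,\mathbb I$ and $\varsigma\ge0$ is fixed. This is the Navier--Stokes system if $\nu>0$ and the Euler system if $\nu=0$. We suppose
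\begin{equation}\label{press}
\begin{gathered}
p\in C^1[0,\infty)\cap C^\infty(0,\infty),\quad p(0)=0,\quad p'>0\text{ in }(0,\infty),\\
\lim_{\vr\to\infty}p'(\vr)/\vr^{\gamma-1}\in(0,\infty)\quad\text{for some }\gamma>d/2 .
\end{gathered}
\end{equation}
Let $P(\vr)=\vr\int_1^\vr p(z)z^{-2}\,dz$ and $e=\frac12\vr|\vu|^2+P(\vr)$. For $\nu>0$, a \emph{finite energy weak solution} is a weak solution with $\vr\ge0$ and $\vu\in L^2_tH^1_x$ that satisfies
\[
\int e(t)\,dx+\nu\int_0^t\!\!\int\mathbb S(\nabla\vu):\nabla\vu\,dx\,dt'\le\int e(0)\,dx\quad\text{for a.a. }t .
\]
Such solutions exist globally in time \cite{Li,Fe}. For $\nu=0$, an \emph{admissible entropy solution} is, as in \cite{CF}, a weak solution that satisfies
\begin{equation}\label{ent}
\partial_te+\Div\big((e+p(\vr))\vu\big)\le0
\end{equation}
weakly, with the initial energy included in the weak formulation.

\subsection{Viscosity limits, main result}

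\begin{Definition}[\bf Viscosity limit]
A pair $(\vr,\vu)$ is a \emph{viscosity limit} on $[0,T]$ for given initial data if there is a sequence $\nu_i\to0$ with the following property. For every choice of finite energy weak solutions $(\vr^i,\vu^i)$ with viscosity $\nu_i$ and exactly these data,
\[
(\vr^i,\vr^i\vu^i)\to(\vr,\vr\vu)\quad\text{in }L^\infty(0,T;L^1(\Td)).
\]
\end{Definition}

\begin{mdframed}
\begin{Theorem}[\bf Density of data with no vanishing viscosity limit]\label{main}
Let $d=2,3$ and let $p$ satisfy \eqref{press}. Let $\vr_0>0$ and $\vu_0$ be smooth, $\ep>0$ and $1\le q<\infty$. Then there are data
\[
0<\vr_{0,\ep}\in C^\infty(\Td),\quad \vu_{0,\ep}\in\bigcap_{r<\infty}W^{1,r}(\Td),\quad
\|\vr_{0,\ep}-\vr_0\|_{L^q}+\|\vu_{0,\ep}-\vu_0\|_{L^q}<\ep,
\]
a time $T>0$, and a family $\mathcal F$ of viscosity limits on $[0,T]$ for these data such that:
\begin{enumerate}
\item[(i)] Every $(\vr,\vu)\in\mathcal F$ is an admissible entropy solution, with equality in \eqref{ent}. The density is positive and Lipschitz, and $\partial_t\vu,\nabla\vu\in L^\infty(0,T;L^r)$ for all $r<\infty$.
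\item[(ii)] For every $0<\tau\le T$, the members of $\mathcal F$ have a continuum of different restrictions to $[0,\tau]$.
\end{enumerate}
In particular, no family $(\vr^\nu,\vr^\nu\vu^\nu)_{\nu>0}$ of finite energy weak solutions with these data converges as $\nu\to0$, even in distributions, on any interval $(0,\tau)$.
\end{Theorem}
\end{mdframed}

These data are wild in the sense of \cite{CF}. Density of wild data with global solutions was proved by Chen, Vasseur and Yu \cite{CVY} for the total energy inequality, and by Boutros and Markfelder \cite{BM} for \eqref{ent}. Giri and Kwon \cite{GK} constructed non-unique entropy solutions with H\"older exponent below $1/7$. These works do not identify their solutions as viscosity limits.

For the \emph{incompressible} planar Euler system, Vishik \cite{Vi,ABC} derived non-uniqueness with a force from an unstable vortex, and the corresponding viscous limit is studied in \cite{ACM}. Non-uniqueness without force was obtained very recently by Choi \cite{Ch}, Coiculescu \cite{Co}, and Hou, Qin, Song and Zhang \cite{HQSZ}; see also the preprint \cite{Hex} on vanishing-viscosity solutions. We do not use these results.

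Our data contain a nested sequence of unstable vortices. Each of them, once perturbed, perturbs the next larger one, and the whole cascade takes finite time. This is the scenario of Lorenz \cite{Lo}; compare the lacunary construction of Coiculescu and Palasek \cite{CP}. Viscosity stops the cascade at small scales, so its size decides which perturbation of the data starts it. A winding number argument then lets us prescribe the outcome along a sequence of viscosities.

The small vortices leave the perturbative regime almost at once, and the sound they emit must not steepen into shocks. The main analytical step is therefore an estimate of the acoustic part of the flow, uniform in $\nu$, in the presence of unbounded vorticity (Proposition \ref{apriori}). It combines material derivatives as in Hoff \cite{Ho}, a regularity index that decreases in time \cite[Chapter 3]{BCD}, and a normal form in the spirit of Shatah \cite{Sh}.

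\section{Vortex ansatz}\label{ans}

Until Section \ref{fin} we work in $\R^2\simeq\mathbb C$. We write $\|\cdot\|_r$ for the $L^r$ norm and $K$ for the Biot--Savart kernel. \emph{Symmetric} means invariant under the rotation by $2\pi/m$, with $m$ from the next lemma.

\subsection{An unstable vortex}

Let $y=re^{i\varphi}$. For $\bar\vu=\Omega(r)y^\perp$ and $\bo=\curl\bar\vu$, set
\[
\cG f=-\bar\vu\cdot\nabla f-(K*f)\cdot\nabla\bo,\qquad Q(f)=\int f\,\bar y^{\,m}\,dy,\qquad
F=-\tfrac{i}{2\pi}r^{-m-1}\bo'(r)e^{im\varphi}.
\]

\begin{Lemma}\label{vortex}
There are $m\ge3$, $\Omega\in C_c^\infty(\frac12,2)$, $\varkappa\in\mathbb C$ with $\sigma=\Re\varkappa>0$, and $\sigma_-\in(0,\sigma)$ with the following properties. There are an eigenfunction $\cG\Phi=\varkappa\Phi$, $\Phi=g(r)e^{im\varphi}$, $g\in C_c^\infty(\frac12,2)$, and a bounded functional $\Pi:H^{-2}\to\mathbb C$ such that, for real symmetric $f$ and $z\in\mathbb C$,
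\[
\Pi(\cG f)=\varkappa\Pi(f),\quad \Pi(\Re(z\Phi))=z,\quad
\big\|e^{\tau\cG}\big(f-\Re(\Pi(f)\Phi)\big)\big\|_{H^{-2}}\le Ce^{\sigma_-\tau}\|f\|_{H^{-2}} .
\]
Moreover $Q(\Re(z\Phi))=q_0z$ and $\Pi(\Re(zF))=f_0z$ with $q_0f_0\ne0$. Finally, $\Pi(\Re(z\Delta\Psi))=z$ for some $\Psi=\psi_0(r)e^{im\varphi}$, $\psi_0\in C_c^\infty(\frac12,2)$.
\end{Lemma}

\begin{proof}
As in \cite{CFMS}, we smooth a piecewise constant vorticity. Ours is a circular version of Rayleigh's triangular jet. Put $s=\log r$ and
\[
(s_1,s_2,s_3)=(-h,0,h),\qquad (a_1,a_2,a_3)=(e^h,-2\cosh h,e^{-h}).
\]
Let $\bo$ vanish near $0$, and let $d\bo/ds$ be $\sum a_i\delta_{s_i}$ mollified by a non-negative kernel supported in $(-\epsilon,\epsilon)$, $\epsilon<h/4$. Since $\sum a_i=\sum a_ie^{2s_i}=0$, the function $\Omega$ is supported in $|s|<2h$.

On the mode $g(r)e^{im\varphi}$, with stream function $\psi(r)e^{im\varphi}$, we have $\cG g=-im(\Omega g-\bo'\psi/r)$. Generalized eigenfunctions with $\Re\varkappa>0$ are therefore smooth and of the form $g=\bo'\xi/r$. On such functions $\cG$ acts as $-iA_m$, where
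\[
A_m\xi=m\Omega\xi+\frac12\int e^{-m|s-s'|}\xi(s')\,d\bo(s')\quad\text{in }L^2(|d\bo|).
\]
The blocks of $A_m$ within each of the three layers are self-adjoint. The other blocks are $O(e^{-mh/2})$, uniformly in $\epsilon$. So the growth rates in the mode $m$ are $O(e^{-mh/2})$.

For fixed $m$, rescale each layer to a fixed interval. Then $A_m$ converges in norm as $\epsilon\to0$. The non-real spectrum of the limit is that of the real $3\times3$ matrix
\[
\operatorname{diag}(0,m\sinh h,0)+\tfrac12\big(e^{-mh|i-j|}a_j\big)_{i,j},
\]
which has at most one eigenvalue in the upper half-plane, counted with multiplicity. Take $h=3/(2m_0)$ and $m=m_0$. As $m_0\to\infty$, the matrix tends to one that acts on the vectors $(x_1,x_2,x_1)$ by
\[
\frac12\begin{pmatrix}1+e^{-3}&-2e^{-3/2}\\2e^{-3/2}&1\end{pmatrix},
\]
whose eigenvalues are not real. Fix $m_0$ large and then $\epsilon$ small. Let $m$ be the largest of the integers $\ge3$ with maximal growth rate $\sigma$. In this mode the rate $\sigma$ is attained by a single simple eigenvalue $\varkappa=-imc_0$, and the modes $2m,3m,\dots$ grow more slowly.

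On the symmetric subspace of $H^{-2}$, the operator $\cG$ is a compact perturbation of the generator of a polynomially bounded group. So its essential growth bound is at most zero, and the stated spectral decomposition holds \cite[Theorem V.3.1]{EN}. By the symmetry of the Green function, $\Pi(f)$ is a multiple of $\int f\xi e^{-im\varphi}dy$ with $\xi=\psi/(\Omega-c_0)$.

Up to non-zero factors, $q_0=\int r^{m}g\,r\,dr$ and $f_0=\int r^{-m}g\,r\,dr$. These are, again up to such factors, the coefficients of $r^{-m}$ in $\psi$ for $r>2$ and of $r^m$ for $r<\frac12$. Neither vanishes, because $\psi\not\equiv0$ solves a regular linear ODE of second order. Finally, $\xi e^{-im\varphi}$ decays and is harmonic outside the annulus $\frac12<r<2$. Hence it is not harmonic in the annulus, which gives $\Psi$.
\end{proof}

\subsection{Perturbations of the vortex}

For $0<R\le1$ let
\[
W_R(y)=(|y|^2+R^2)^{1/4}(1+|y|^2)^{-m-2},\quad \|f\|_{(R)}=\sup\frac{|f|}{W_R},\quad
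\cM(f)=\int|f|(|y|^m+|y|^{2m})\,dy .
\]
Then $\cM(f)\le C\|f\|_{(R)}$. The average of $K(y-y')$ over the $m$ rotations of $y'$ is $O(|y|^2/|y'|^3)$ for $|y'|>2|y|$, as observed by Elgindi and Jeong \cite{EJ}. Hence, for symmetric $f$,
\begin{equation}\label{BS}
|K*f|\le C\|f\|_\infty|y|,\qquad |K*f|\le C\|f\|_{(R)}\min\{1,|y|(|y|+R)^{1/2}\}.
\end{equation}
The use of two norms in the next lemma goes back to \cite{BGS,Lin}.

\begin{Lemma}\label{lin}
Let $\zeta$ be a smooth, rapidly decaying, real symmetric solution of
\[
\partial_\tau\zeta-\cG\zeta+\Div(V\zeta)-\Div(\hat\nu\nabla\zeta)=G+G',
\]
where $\hat\nu>0$ and, for some function $\sr(\tau)$,
\[
\frac{|V\cdot\nabla W_R|}{W_R}+|\Div V|+\frac{|V|}{1+|y|^2}+\frac{\|\hat\nu\|_{W^{1,\infty}}}{R^2}\le\sr,\qquad
\|G'\|_{(R)}\le\sr\|\zeta\|_{(R)} .
\]
Put $\mathsf g=\|G\|_{(R)}+\sr\|\zeta\|_{(R)}$ and $\zeta^\perp=\zeta-\Re(\Pi(\zeta)\Phi)$. Then
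\begin{equation}\label{D1}
\Big|\Big(\frac d{d\tau}-\varkappa\Big)\Pi(\zeta)\Big|\le C\mathsf g,\qquad
\|\zeta^\perp(\tau)\|_{(R)}\le Ce^{\sigma_-\tau}\Big(\|\zeta(0)\|_{(R)}+\int_0^\tau e^{-\sigma_-s}\mathsf g\,ds\Big).
\end{equation}
As long as $\int_0^\tau\sr\le1$, we also have
\begin{equation}\label{D2}
\|\zeta(\tau)\|_{(R)}\le Ce^{\sigma\tau}\Big(\|\zeta(0)\|_{(R)}+\int_0^\tau e^{-\sigma s}\|G\|_{(R)}\,ds\Big).
\end{equation}
The constants depend only on the vortex.
\end{Lemma}

\begin{proof}
We have $\|\partial_\tau\zeta-\cG\zeta\|_{H^{-2}}\le C\mathsf g$. So Lemma \ref{vortex} gives \eqref{D1} with $\zeta^\perp$ measured in $H^{-2}$. The function $\zeta^\perp$ solves the same equation as $\zeta$, with a right-hand side of weighted norm at most $C\mathsf g$. Since $\bar\vu\cdot\nabla W_R=0$, the maximum principle gives
\[
\frac{d^+}{d\tau}\|\zeta^\perp\|_{(R)}\le C\sup_{|y|<2}|K*\zeta^\perp|+C\mathsf g
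\le\frac{\sigma_-}2\|\zeta^\perp\|_{(R)}+C\|\zeta^\perp\|_{H^{-2}}+C\mathsf g .
\]
In the last step we cut off $K$ near $0$ and near infinity. This proves \eqref{D1}, and \eqref{D2} follows by Gronwall's lemma.
\end{proof}

\subsection{The initial velocity}

A number $\Lambda\in(1,2)$, depending only on the vortex, will be fixed in Section \ref{casc}. Set
\begin{gather*}
\theta=\frac1{1000},\qquad A=2+\frac{m+3}{1-\Lambda^{-1/2}},\qquad b=1+\frac\theta{6A}\le\sqrt\Lambda,\qquad \beta=1+\frac{\log\Lambda}{\log b},\\
\lambda_j=\Lambda^j,\qquad \ell_j=\exp(-b^j),\qquad \eta_j=\ell_{j+1}/\ell_j=\ell_j^{\,b-1}.
\end{gather*}
Given integers $n_0<n_1<\cdots$ and phases $\vartheta_1,\vartheta_2,\dots$, define
\begin{equation}\label{data}
\vv(x)=\sum_{j\ge n_0}\lambda_j\ell_j\big[\bar\vu+\nabla^\perp\Re(\mathsf s_j\Psi)\big]\Big(\frac x{\ell_j}\Big),\qquad
\mathsf s_j=\begin{cases}\eta_j^Ae^{i\vartheta_l}&\text{if }j=n_l,\ l\ge1,\\0&\text{otherwise.}\end{cases}
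\end{equation}
We call the $j$-th term \emph{level} $j$. Put
\[
\nu_l=\ell_{n_l}\ell_{n_l+1},\qquad \bar n_l=\lceil3\beta n_l\rceil,
\]
and let $\vv^l$ be the sum of the levels $j\le\bar n_l$. We require $n_{l+1}>\bar n_l$, so that $\vv^l$ involves only $\vartheta_1,\dots,\vartheta_l$.

\section{Estimates independent of the viscosity}\label{apr}

We consider \eqref{NS} for planar flows. Write $D=\partial_t+\vu\cdot\nabla$, $\Theta=\Div\vu$, $\omega=\curl\vu$, $L=\log(1/\nu)$, and
\[
\cL\vu=\Div\mathbb S(\nabla\vu)=\nabla^\perp\omega+\bar\varsigma\nabla\Theta,\qquad\bar\varsigma=2-\tfrac2d+\varsigma\ge1 .
\]

\begin{Proposition}[\bf Uniform existence]\label{apriori}
Given $\beta\ge1$ and $C_0,C_1,\dots$, there are $T,C,\bar\nu>0$ with the following property. Let $0<\nu<\bar\nu$, and let $\vu^{\rm in}\in C_c^\infty(\R^2)$ be solenoidal with
\begin{gather*}
\|\vu^{\rm in}\|_{H^{7/4}}\le C_0,\qquad \|\curl\vu^{\rm in}\|_r\le C_0r^{\beta-1}\quad(2\le r<\infty),\\
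\|\vu^{\rm in}\|_{H^2}\le L^{C_0},\qquad \|\vu^{\rm in}\|_{H^k}\le C_k\exp(kL^{C_0})\quad(k\ge3).
\end{gather*}
Then \eqref{NS} with data $(1,\vu^{\rm in})$ has a smooth solution on $[0,T]$, and
\begin{gather}
\tfrac12\le\vr\le2,\quad \|\vu\|_2+\|(\nabla\vr,\nabla^2\Delta^{-1}\Theta)\|_{L^2\cap L^\infty}\le C,\quad \|\nabla\vu\|_r\le Cr^\beta\ \ (2\le r<\infty),\label{Aa}\\
|\nabla^2\Delta^{-1}\Theta(t,x)-\nabla^2\Delta^{-1}\Theta(t,0)|\le C(|x|^\theta+\nu^\theta),\qquad \|(\vr-1,\vu)\|_{H^5}\le e^{L^C},\label{Ab}\\
\nu\int_0^T\|\nabla^2\vu\|_\infty\,dt\le\nu^{1/4},\qquad \int_0^T\big(\|\nabla\vu\|_\infty+\nu\|\nabla^2\vu\|_4^2\big)\,dt\le CL^{2\beta}.\label{Ac}
\end{gather}
\end{Proposition}

The pairs $(\nu,\vu^{\rm in})=(\nu_l,\vv^l)$ satisfy the hypotheses, with constants independent of the indices $n_l$ and the phases. Indeed, $L\simeq b^{n_l}$ and $\sum_j\lambda_j\ell_j^{2/r}\le Cr^{\beta-1}$. It is important that $\theta$ does not depend on $\beta$.

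The rest of this section is the proof. Here $o(1)$ refers to $\nu\to0$. Let $c=\sqrt{p'(\vr)}$, $\sq=\int_1^\vr\sqrt{p'(z)}\,dz/z$ and $U=(\sq,\vu)$. Then
\[
D\sq+c\,\Theta=0,\qquad D\vu+c\nabla\sq=\nu\vr^{-1}\cL\vu .
\]
By local existence and continuation of smooth solutions, it suffices to assume
\begin{equation}\label{boot}
\tfrac12\le\vr\le2,\qquad \Gamma:=\|\nabla U\|_\infty\le\nu^{-\theta},\qquad \|(\nabla p,Dp)\|_{L^2\cap L^\infty}\le1
\end{equation}
on an initial subinterval of $[0,T]$, $T\le1$, and to improve these bounds. The energy balance gives $\|U\|_2\le C$.

\subsection{Initial layer and high frequencies}

We start with the estimate of Matsumura and Nishida \cite{MN}, keeping track of $\nu$. For $|\alpha|=k\ge1$ put
\[
\vw_\alpha=\partial^\alpha\vu+\nu\bar\varsigma(\vr c)^{-1}\nabla\partial^\alpha\sq .
\]
By the Moser inequalities, the three quantities
\[
D\partial^\alpha\sq+c\,\partial^\alpha\Theta,\quad
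D\partial^\alpha\vu+c\nabla\partial^\alpha\sq-\nu\vr^{-1}\cL\partial^\alpha\vu,\quad
D\vw_\alpha+c\nabla\partial^\alpha\sq-\nu\vr^{-1}\nabla^\perp\partial^\alpha\omega
\]
are bounded in $L^2$ by $C\Gamma(\|\nabla^kU\|_2+\nu\|\nabla^{k+1}U\|_2)$. Test them with $2\partial^\alpha\sq$, $\partial^\alpha\vu$ and $\vw_\alpha$, and use $\curl\vw_\alpha=\partial^\alpha\omega+O(\nu\Gamma|\nabla^{k+1}\sq|)$. For the resulting energy $E_k\simeq\|\nabla^kU\|_2^2+\nu^2\|\nabla^{k+1}\sq\|_2^2$ we get
\begin{equation}\label{E}
E_k'+C^{-1}\nu\|\nabla^{k+1}U\|_2^2\le C\Gamma E_k,\qquad C=C(k).
\end{equation}

\emph{Initial layer.} Let $t\le t_0:=\nu^{1/100}$. Then $\int_0^t\Gamma\le1$, and \eqref{E} yields
\[
\|U\|_{H^2}^2+\nu\int_0^t\|\nabla^3U\|_2^2\le L^C,\qquad \|U\|_{H^5}\le e^{L^C}.
\]
The logarithmic Sobolev inequality gives $\Gamma\le L^C$ and $\|\nabla^2\vu\|_\infty\le L^C(1+\|\nabla^3\vu\|_2)$. Next, the quantities
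\[
D\nabla\sq+c\nabla\Theta,\qquad D\Theta+c\Delta\sq-\nu\bar\varsigma\Div(\vr^{-1}\nabla\Theta)-\nu\nabla\vr^{-1}\cdot\nabla^\perp\omega
\]
are quadratic in $\nabla U$. The $H^1$ energy estimate gives $\frac d{dt}\|(\nabla\sq,\Theta)\|_{H^1}^2\le L^C$. Since $\nabla\sq$ and $\Theta$ vanish initially,
\begin{equation}\label{layer}
\|(\nabla\sq,\Theta)\|_{H^1}+\|(\nabla\sq,\nabla^2\Delta^{-1}\Theta)\|_\infty\le\nu^{1/200}L^C,\qquad \|\vu\|_{H^{7/4}}\le C .
\end{equation}
The last bound follows by interpolation from $\|\vu-\vu^{\rm in}\|_2\le t_0L^C$. Thus \eqref{boot} is improved on $[0,t_0]$.

\emph{High frequencies.} Let $M_0=\nu^{-0.51}$. Since $E_k\le CM_0^{-2}\|\nabla^{k+1}U\|_2^2+CM_0^{2k}$, inequality \eqref{E} damps $E_k$ at a rate of order $\nu M_0^2=\nu^{-0.02}\gg\Gamma$. So $\|\nabla^kU\|_2\le C(k)M_0^k$ for $t\ge t_0$, for each fixed $k$ and small $\nu$. Set
\[
M=\nu^{-0.52}.
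\]
Each of the finitely many expressions in $U$ and its derivatives used below has $H^k$ norm at most $C(k)M_0^{k+C}$. Its part at frequencies above $M$ is therefore $O(\nu^{10})$ in $H^{10}$. Consequently, \emph{for $t\ge t_0$ we may use the Bernstein inequalities at frequency $M$}, with negligible errors.

In particular $\|\nabla^2\vu\|_\infty\le CM\nu^{-\theta}$ for $t\ge t_0$, and the first bound in \eqref{Ac} follows. The vorticity solves
\begin{equation}\label{vort}
\partial_t\omega+\Div(\vu\omega)-\nu\Div(\vr^{-1}\nabla\omega)=\nu\bar\varsigma\nabla^\perp\vr^{-1}\cdot\nabla\Theta .
\end{equation}
The right-hand side is $O(\nu^{1/4})$ in $L^1_t(L^2\cap L^\infty)$, and $\Theta$ is bounded. Hence $\|\omega\|_r\le Cr^{\beta-1}$ and $\|\nabla\vu\|_r\le Cr^\beta$. Let $P_\mu$, $\mu=1,2,4,\dots$, be radial Littlewood--Paley projections. We obtain
\begin{equation}\label{logl}
\|\nabla P_{\le\mu}\vu\|_\infty\le C\log^\beta(2+\mu),\qquad \Gamma\le CL^\beta\quad\text{for }t\ge t_0 .
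\end{equation}
Using \eqref{E} from time $t_0$ with $k=1$, and then with $k=2$, we find $\nu\int\|\nabla^2U\|_2^2\le CL^\beta$ and $\nu^2\int\|\nabla^3U\|_2^2\le CL^{2\beta}$. As $\|\nabla^2\vu\|_4^2\le C\Gamma\|\nabla^3\vu\|_2$, this and the bounds in the initial layer complete \eqref{Ac}.

It remains to bound $\nabla p$ and $Dp$ in $C^\theta$ for $t\ge t_0$, and to improve their bound in \eqref{boot}.

\subsection{Material derivatives}

Let $B^s=B^s_{2,\infty}(\R^2)$ and $\{f,g\}=\nabla^\perp f\cdot\nabla g$. We use three consequences of Bony's decomposition \cite[Chapter 2]{BCD}. For the remainder in (F2), write $\{f,g\}=\nabla^\perp\cdot(f\nabla g)$.
\begin{enumerate}
\item[(F1)] If $a\in L^\infty$ and $\nabla a\in L^2$, multiplication by $a$ is bounded on $B^s$ for $|s|<1$.
\item[(F2)] $\|\{f,g\}\|_{B^{\alpha+\alpha'-2}}\le C\|f\|_{B^\alpha_{r,\infty}}\|g\|_{B^{\alpha'}_{r',\infty}}$ if $\frac1r+\frac1{r'}=\frac12$ and $\alpha,\alpha'<1<\alpha+\alpha'$. Also $\|\{f,g\}\|_{B^{s-1}}\le C\|\nabla f\|_\infty\|g\|_{B^s}$ for $0<s<1$.
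\item[(F3)] $\|\nabla[P_\mu,a]g\|_2\le C\mu^{1-s}\|\nabla a\|_\infty\|g\|_{B^{s-1}}$ for $0<s<1$.
\end{enumerate}

Let $t\ge t_0$ and $s\in[\frac1{400},\frac1{200}]$. Set $\sv=1/\vr$, $\sk=\vr p'(\vr)$, $h=P'(\vr)$, ${\bf f}=\nu\sv\cL\vu$, and
\[
(\sv_j,p_j,\vu_j)=D^j(\sv,p,\vu),\qquad \cC_j=\cof\nabla\vu_j .
\]
Thus $\vu_1=-\nabla h+{\bf f}$ and $p_1=-\sk\Theta$. Write \eqref{NS} in Lagrangian coordinates based at time $t$, and differentiate in time. The cofactor is linear in dimension two, so
\begin{align}
\vr\sv_2&=\Div\vu_1+2\det\nabla\vu,&&\vr\vu_2+\nabla p_1+\cC_0\nabla p=\nu\Div\Sigma_1,\label{L2}\\
\vr\sv_3&=\Div\vu_2+3\cC_0:\nabla\vu_1,&&\vr\vu_3+\nabla p_2+2\cC_0\nabla p_1+\cC_1\nabla p=\nu\Div\Sigma_2,\label{L3}
\end{align}
and
\begin{equation}\label{L4}
\begin{gathered}
\vr\sv_4=\Div\vu_3+4\cC_0:\nabla\vu_2+3\cC_1:\nabla\vu_1,\\
\vr\vu_4+\nabla p_3+3\cC_0\nabla p_2+3\cC_1\nabla p_1+\cC_2\nabla p=\nu\Div\Sigma_3 .
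\end{gathered}
\end{equation}
Every term with a $\cC_j$ is a sum of Jacobians $\{\cdot,\cdot\}$. The tensor $\Sigma_j-\mathbb S(\nabla\vu_j)$ is a sum of products of at least two factors $\nabla\vu_{j_i}$, with $\sum(j_i+1)=j+1$. Our unknown is
\[
Z=(Z_1,Z_2)=(-\vr\sv_3,\ \vr\vu_3).
\]

\begin{Lemma}\label{ell}
Let $\|Z(t)\|_{B^{s-1}}\le\mathcal W$. Then at time $t$
\begin{gather}
\|(p_2,\vu_2)\|_{B^s}+\|(\nabla p,p_1)\|_{H^1\cap C^\theta}+\|\vu_1\|_{C^\theta}\le C(\mathcal W),\label{el1}\\
\|(Z_1+\Div\vu_2,\ Z_2+\nabla p_2,\ \curl\vu_2)\|_{B^{-1/2}}\le C(\mathcal W),\label{el2}
\end{gather}
and, with $\|(F_1,F_2)\|_{B^{s-1}}\le C(\mathcal W)$,
\begin{equation}\label{Z}
\begin{split}
\partial_tZ_1+\Div(Z_1\vu)+\Div(Z_2/\vr)&=-4\cC_0:\nabla\vu_2+F_1,\\
\partial_tZ_2+\Div(Z_2\otimes\vu)+\nabla(\sk Z_1)-\nu\cL(Z_2/\vr)&=-3\cC_0\nabla p_2+F_2 .
\end{split}
\end{equation}
Moreover, $\|Z(t_0)\|_{B^{s-1}}\le C$ with no assumption on $Z$.
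\end{Lemma}

\begin{proof}
Let $X=1+\|(p_2,\vu_2,\nabla p_1,\nabla^2h)\|_2$. Note that $\Div{\bf f}=\nu\bar\varsigma\sv\Delta\Theta+\nu\nabla\sv\cdot\cL\vu$. The Bernstein inequalities give
\begin{gather*}
\|\Div{\bf f}\|_2\le C\nu MX,\qquad \|\nabla\vu_1\|_2+\|\Sigma_1\|_2\le C\nu M^2X,\\
\|\Sigma_2\|_2\le CMX,\qquad \|\Sigma_3-\mathbb S(\nabla\vu_3)\|_2\le CM(\nu M^2X)^2 .
\end{gather*}
Since $\nu M^{7/4}$ and $\nu^3M^{11/2}$ are positive powers of $\nu$, it follows that
\begin{equation}\label{visc}
\begin{gathered}
\|{\bf f}\|_{B^{3/4}_{r,\infty}}=o(1)\quad(2\le r\le\infty),\qquad \|\nu\Div\Sigma_3-\nu\cL\vu_3\|_{H^{-1/2}}=o(1)X^2,\\
\|(\Div{\bf f},\nu\Div\Sigma_1)\|_{H^{1/2}}+\|\nu\Div\Sigma_2\|_{H^{-1/2}}=o(1)X .
\end{gathered}
\end{equation}
Let $a$ denote various smooth functions of $\vr$. Equations \eqref{L2} can be written as
\begin{equation}\label{L2b}
p_2/\sk=\Delta h-\Div{\bf f}-2\det\nabla\vu+ap_1^2,\qquad
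\vu_2=-\nabla(\sv p_1)+\partial_ih\nabla u^i+\nu\sv\Div\Sigma_1 .
\end{equation}
They imply
\[
X\le C(1+\|(p_2,\vu_2)\|_2),\qquad \|(p_2,\vu_2)\|_{H^{-1}}\le C+o(1)X .
\]
The functions $p_1$, $\nabla h$ and $\vu_1$ are $O(X)$ in $B^{3/4}$, and $\vu$ is bounded in $C^{3/4}$. By (F2), \eqref{L3} and the curl of the second equation in \eqref{L2b}, the left-hand side of \eqref{el2} is at most $CX$. Hence $\|(p_2,\vu_2)\|_{B^s}\le C(X+\mathcal W)$. Interpolating $L^2$ between $B^s$ and $H^{-1}$, we obtain $X\le C(1+\mathcal W)$.

Define $r_0$ by $1-2/r_0=3s/4$. Then $B^s\subset L^{r_0}$, so \eqref{L2b} bounds $\nabla h$ and $p_1$ in
\[
W^{1,r_0}\subset C^\theta\cap B^{1/2+3s/4}_{4,\infty}.
\]
This proves \eqref{el1} and \eqref{el2}. System \eqref{Z} is \eqref{L4} with
\[
F_1=-3\cC_1:\nabla\vu_1,\qquad
F_2=-3\cC_1\nabla p_1-\cC_2\nabla p+\nabla(ap_1p_2+ap_1^3)+\nu\Div\Sigma_3-\nu\cL\vu_3 .
\]
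The terms with $\cC_1$ are bounded by (F2) with $r=r'=4$, and $\cC_2\nabla p$ by the second part of (F2). The remaining terms are bounded by (F1) and \eqref{visc}.

At time $t_0$, \eqref{layer} and the Bernstein inequality bound $(\nabla\sq,\Theta)$ in $H^{1+s}$, and $\nabla\vu$ is bounded in $H^{3/4}$. So \eqref{L2b} and \eqref{visc} bound first $X$ and then $\|(p_2,\vu_2)\|_{H^s}$. As the left-hand side of \eqref{el2} is at most $CX$, the bound on $Z(t_0)$ follows.
\end{proof}

\subsection{Acoustic energy}

Let $s=s(t)=(2-t/T)/400$, and assume $\|Z(t)\|_{B^{s(t)-1}}\le\mathcal W$ on an interval starting at $t_0$. We improve this bound for a fixed large $\mathcal W$ and small $T$. Constants may now depend on $\mathcal W$, but not on $T$.

Fix $\mu$, and put $c_\mu=\mu^{1-s(t)}$ and $L_\mu=\log(2+\mu)$. The choice of $s(t)$ gives
\begin{equation}\label{gain}
\int_{t_0}^tL_\mu c_\mu^2\,dt'\le CTc_\mu(t)^2 .
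\end{equation}
For a vector field $\vb$ define
\begin{align*}
\cB_1[\vb]&=\vb\cdot\nabla P_\mu Z_1-P_\mu\Div(Z_1\vb)-4P_\mu(\cof\nabla\vb:\nabla\vu_2),\\
\cB_2[\vb]&=\vb\cdot\nabla P_\mu Z_2-P_\mu\Div(Z_2\otimes\vb)-3P_\mu(\cof\nabla\vb\,\nabla p_2).
\end{align*}
By (F2) and (F3), $\|\cB_j[\vb]\|_2\le C\|\nabla\vb\|_\infty c_\mu$. If $\vb$ has frequency $\mu'\gg\mu$, the divergence structure gives an extra factor $(\mu/\mu')^s$. In particular $\|\cB_j[\vu]\|_2\le CL_\mu^\beta c_\mu$ by \eqref{logl}.

Apply $P_\mu$ to \eqref{Z} and use (F3). For $\mathcal E_\mu=\frac12\int(\sk|P_\mu Z_1|^2+\sv|P_\mu Z_2|^2)$ we get
\begin{equation}\label{Emu}
\mathcal E_\mu'+C^{-1}\nu\|\nabla P_\mu Z_2\|_2^2\le\int\big(\sk\,\cB_1[\vu]P_\mu Z_1+\sv\,\cB_2[\vu]\cdot P_\mu Z_2\big)+Cc_\mu^2\le CL_\mu^\beta c_\mu^2 .
\end{equation}
More generally, let $\cA$ be a Fourier multiplier with symbol $\mathfrak a(\xi/\mu)$, where $\mathfrak a$ is supported in $\frac1{4H}\le|\xi|\le4H$ and $1\le H\le\mu$. The same bounds, summed over dyadic pieces, give
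\begin{equation}\label{wave}
\|D\cA Z_1+\sv\Div\cA Z_2\|_2+\|D\cA Z_2+\sk\nabla\cA Z_1\|_2\le CH^C\|\mathfrak a\|_{C^4}(L_\mu^\beta+\nu\mu^2)c_\mu .
\end{equation}
The factor $L_\mu^\beta$ in \eqref{Emu} is too large for \eqref{gain}. We claim that nevertheless, if $T$ is small,
\begin{equation}\label{claim}
\mathcal E_\mu(t)\le4\mathcal E_\mu(t_0)+c_\mu(t)^2\quad\text{for all }\mu .
\end{equation}
For $\mu>2M$ the left-hand side is negligible. For $\mu$ below any fixed threshold, \eqref{claim} follows from \eqref{Emu}. So let $\mu\le2M$ be large in terms of $\mathcal W$.

\emph{Case 1: $\nu\mu^2\ge L_\mu^{\beta+1}$.} By \eqref{wave} and $\nu^2M^3\le1$,
\[
\frac d{dt}\,\nu\!\int P_\mu Z_2\cdot\nabla P_\mu Z_1\le-C^{-1}\nu\mu^2\|P_\mu Z_1\|_2^2+C\nu\mu^2\|P_\mu Z_2\|_2^2+Cc_\mu^2 .
\]
Add a small multiple of this to \eqref{Emu}. As $\nu\mu=o(1)$, we obtain a quantity $\tilde{\mathcal E}\in[\frac12\mathcal E_\mu,2\mathcal E_\mu]$ with $\tilde{\mathcal E}'+C^{-1}\nu\mu^2\tilde{\mathcal E}\le CL_\mu^\beta c_\mu^2$. This gives \eqref{claim}.

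\emph{Case 2: $\nu\mu^2<L_\mu^{\beta+1}$.} We show that the dangerous part of \eqref{Emu} is a time derivative. Let $H=L_\mu^{400\beta}$, let $J$ be a large power of $L_\mu$ chosen below, and set
\[
\vb=(P_{\le\mu H/16}-P_{\le J})\vu,\qquad \vb_1=\sk\vb,\qquad \vb_2=\sv\vb .
\]
By \eqref{logl},
\[
\|\cB_j[\vu-\vb]\|_2\le C(\log^\beta J+L_\mu^\beta H^{-s})c_\mu\le CL_\mu c_\mu,
\]
which is acceptable in view of \eqref{gain}. The bound on $\|\nabla\vu\|_8$ gives $\|[\vu\cdot\nabla,P_{\le\mu'}]\vu\|_\infty\le C(\mu')^{-1/2}$. Since $\vu_1$ and $\Theta$ are bounded in $C^\theta$, it follows that
\begin{equation}\label{smallb}
\|\vb\|_\infty+\|D\vb\|_\infty+\|\Div\vb_j\|_\infty\le CJ^{-\theta}.
\end{equation}

Let $\tilde P$ be a radial cut-off equal to $1$ for $\mu/H\le|\xi|\le\mu H$ and supported in $\mu/(2H)\le|\xi|\le2\mu H$. Put
\[
Y_1=\tilde PZ_1,\qquad Y_2=|\nabla|^{-1}\Div\tilde PZ_2 .
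\]
In the integral of \eqref{Emu}, with $\vb$ in place of $\vu$, make the replacements
\[
Z_1\to Y_1,\qquad \nabla\vu_2\to-\nabla^2\Delta^{-1}Y_1,\qquad Z_2,\ -\nabla p_2\to-\nabla|\nabla|^{-1}Y_2 .
\]
Frequencies above $\mu H$ do not contribute. By \eqref{el2}, the error is at most
\[
CL_\mu^\beta\big(H^{s-1}c_\mu+(\mu H)^{1/2}\big)c_\mu\le Cc_\mu^2 .
\]
Next move the weights $\sk$ and $\sv$ onto $\vb$. With the Jacobians in divergence form, this produces commutators of $\nabla P_\mu$ with Lipschitz functions, and costs $CH\|\vb\|_\infty c_\mu^2$. Up to a constant factor, we are left with
\[
\mathcal I_j=\iint\hat\vb_j(\eta)\cdot S_j(\xi,\xi')\,\hat Y_j(\xi)\hat Y_j(-\xi')\,d\xi\,d\xi',\qquad\eta=\xi'-\xi,\quad j=1,2 .
\]
Here, with $\chi,\chi'$ the values of the symbol of $P_\mu$ at $\xi,\xi'$,
\begin{align*}
S_1&=\chi'(\chi\xi-\chi'\xi')+4\chi'^2\big(\eta-|\xi|^{-2}(\eta\cdot\xi)\xi\big),\\
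|\xi||\xi'|S_2&=\chi'(\xi\cdot\xi')(\chi\xi-\chi'\xi')+3\chi'^2\big((\xi\cdot\xi')\eta-(\eta\cdot\xi')\xi\big).
\end{align*}
Substitute $\xi=\bar\xi-\eta/2$ and $\xi'=\bar\xi+\eta/2$ in the vector factors, to write $S_j=S_j'\bar\xi+S_j''\eta$ with scalar symbols $S_j',S_j''$. The part $S_j''\eta$ involves only $\Div\vb_j$.

The substitution $(\xi,\xi')\mapsto(-\xi',-\xi)$ fixes $\eta$ and reverses $\bar\xi$. So only the part of $S_j'$ that is odd under this substitution contributes to $\mathcal I_j$. On the set $|\xi|=|\xi'|$ we have
\[
\chi=\chi',\qquad \eta\cdot\xi'=-\eta\cdot\xi=|\eta|^2/2 .
\]
There $S_j'$ depends only on $|\xi|$ and $|\eta|$, and its odd part vanishes. The odd part is therefore a smooth multiple of $|\xi|^2-|\xi'|^2$.

Rescale by $\mu$ and expand the quotient and $S_j''$ in Fourier series on the support of $\hat Y_j\otimes\hat Y_j$. This writes them as sums of products $\mathfrak a(\xi)\mathfrak a'(-\xi')$ with $\sum\|\mathfrak a\|_{C^4}\|\mathfrak a'\|_{C^4}\le H^C$. Thus, up to $O(H^CJ^{-\theta}c_\mu^2)$, the integral $\mathcal I_j$ is a sum of terms
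\begin{equation}\label{wr}
\mu^{-1}\int b_j^i\,\big(|\nabla|^2\cA Y_j\ \cA'Y_j-\cA Y_j\ |\nabla|^2\cA'Y_j\big)\,dx .
\end{equation}
Up to the errors in \eqref{wave}, $D\cA Y_1=-\sv|\nabla|\cA Y_2$ and $D\cA Y_2=\sk|\nabla|\cA Y_1$. Hence, up to these errors,
\[
D\big(|\nabla|\cA Y_2\ \cA'Y_1-\cA Y_1\ |\nabla|\cA'Y_2\big)=\sk\big(|\nabla|^2\cA Y_1\ \cA'Y_1-\cA Y_1\ |\nabla|^2\cA'Y_1\big).
\]
The same holds with $Y_1,Y_2$ exchanged and $-\sv$ in place of $\sk$. Insert this in \eqref{wr} and use \eqref{smallb}. We find
\[
\mathcal I_j=\frac d{dt}N_j+O(L_\mu^CJ^{-\theta}c_\mu^2),\qquad |N_j|\le L_\mu^CJ^{-\theta}c_\mu^2,
\]
where the exponent $C$ does not depend on $J$. Choose $J^\theta=L_\mu^{C+1}$. Integrating \eqref{Emu} and using \eqref{gain}, we get
\[
\mathcal E_\mu(t)\le\mathcal E_\mu(t_0)+C(T+L_\mu^{-1})c_\mu(t)^2 .
\]
This proves \eqref{claim}.

By \eqref{claim} and the last statement of Lemma \ref{ell}, $\|Z\|_{B^{s(t)-1}}$ is bounded independently of $\mathcal W$. So the assumption on $Z$ propagates, and \eqref{el1} holds for $t\ge t_0$. In particular $D(\nabla p,p_1)$ is bounded in $L^2$, whence $\|(\nabla p,p_1)\|_2\le o(1)+CT$ by \eqref{layer}. Interpolation with the $C^\theta$ bound improves \eqref{boot} if $T$ is small. Schauder estimates complete \eqref{Aa} and \eqref{Ab}. Proposition \ref{apriori} is proved. \qed

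\section{The cascade of instabilities}\label{casc}

Fix $l\ge1$, and write $n=n_l$, $n'=n_{l-1}$, $\nu=\nu_l$. Consider the solution with data $(1,\vv^l)$. It is symmetric by uniqueness, and it depends continuously on the last phase $\vartheta_l$.

In this section $C$ depends \emph{only on the vortex}, while $C_\beta$ may also depend on $\Lambda$ and on the constants of Proposition \ref{apriori}. The symbol $o(1)$ refers to $n_0\to\infty$ with $\Lambda$ fixed, and is uniform in all other indices and phases. We take $n_0$ large, and $n$ large in terms of $n'$.

\subsection{Reduction to the vorticity}

For $n_0\le j<n$, let $\omega_j$ solve the linear equation \eqref{vort} with zero right-hand side, starting from the vorticity of level $j$. Define $\omega_n$ in the same way from the sum of the levels $n,\dots,\bar n_l$. The remainder $\omega_*=\omega-\sum\omega_j$ satisfies $\|\omega_*\|_\infty\le C_\beta\nu^{1/4}$.

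Since $m\ge3$, we have $\vu(t,0)=0$ and $\nabla^2\Delta^{-1}\Theta(t,0)=\frac12\Theta(t,0)\mathbb I$. We remove this dilation by putting $a(t)=\vr(t,0)^{-1/2}$ and
\begin{equation}\label{dil}
\tilde x=x/a,\qquad d\tilde t=dt/a^2,\qquad \tilde\omega_j=a^2\omega_j,\qquad \tilde\vu=a\big(\vu-\tfrac12\Theta(t,0)x\big).
\end{equation}
Dropping the tildes, we obtain from \eqref{Aa}, \eqref{Ab} and \eqref{BS}
\begin{equation}\label{red}
\begin{gathered}
\partial_t\omega_j+\Div(\vu\omega_j)=\nu\Div(\vr^{-1}\nabla\omega_j),\qquad \vu=\sum_jK*\omega_j+\vw,\\
|\vw|/|x|+|\Div\vw|\le C_\beta\min\{1,|x|^\theta+\nu^\theta\},\qquad|\nabla\vr|\le C_\beta .
\end{gathered}
\end{equation}

Define times $T_j$ and error levels $\sn_j$, $n_0\le j\le n$, by
\[
T_n=\frac{A\log\eta_n^{-1}}{\sigma\lambda_n},\qquad T_j=T_{j+1}+\frac{(m+3)\log\eta_j^{-1}}{\sigma\lambda_j},\qquad
\sn_j=\eta_j^A\min\{1,(\eta_j/\eta_{n'})^{2A}\}.
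\]
Summing a geometric series gives $\sigma\lambda_jT_j\le(A-2+A\Lambda^{(j-n)/2})\log\eta_j^{-1}$. Either $A\Lambda^{(j-n)/2}\le1$, or $j$ is within a fixed distance of $n$ and $\sn_j\le\eta_j^{2A}$. In both cases
\begin{equation}\label{noise}
\sn_je^{\sigma\lambda_jT_j}\le\eta_j,\qquad T_j\le\bar T_j:=\frac{2A\log\eta_j^{-1}}{\sigma\lambda_j}=o(1).
\end{equation}
By the choice of $b$, we also have $\sn_j\ge\eta_j^{3A}=\ell_j^{\theta/2}$, and $\sn_i\le(\ell_i/\ell_j)^{1/4}\sn_j$ for $i<j$. We only consider $t\le\bar T_{n_0}$. For such times no $L^r$ norm of a sum of the $\omega_j$ more than doubles.

Let $\bo_j$ solve $\partial_t\bo_j=\nu\vr(t,0)^{-1}\Delta\bo_j$, starting from the radial part of $\omega_j(0)$. Put $\zeta_j=\omega_j-\bo_j$. Radial vorticity induces tangential velocity, so
\begin{equation}\label{zeta}
\begin{gathered}
\partial_t\zeta_j+\Div(\vu\zeta_j)-\nu\Div(\vr^{-1}\nabla\zeta_j)=-\sum_i(K*\zeta_i)\cdot\nabla\bo_j+G_j^0,\\
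G_j^0=-\Div(\vw\bo_j)+\nu\Div\big((\vr^{-1}-\vr(t,0)^{-1})\nabla\bo_j\big).
\end{gathered}
\end{equation}

In the \emph{units of level} $j$ we use $y=x/\ell_j$ and $\tau=\lambda_jt$, and divide vorticity by $\lambda_j$ and velocity by $\lambda_j\ell_j$. In these units write $\bo_j=\bo+\varpi_j$, and let
\[
[\varpi_j]=\sup_y\,(1+|y|)^{2m+6}(|\varpi_j|+|y||\nabla\varpi_j|).
\]
For $j<n$ the diffusion time is at most $2\nu t/\ell_j^2\le\eta_n$. The heat kernel gives $[\varpi_j]\le C\eta_n$, and shows that $\bo_j$ is $O(\nu^{10})$ in $C^2(\{|y|<\frac14\})$. The same holds for the part of $\bo_n$ that comes from level $n$. The part coming from a level $i>n$ has zero mean, so it decays like $(1+\nu t/\ell_i^2)^{-3/2}$. It contributes at most $C\lambda_i\ell_i^2/\nu$ to $\int[\varpi_n]\,d\tau$. Thus
\begin{equation}\label{varpi}
\int[\varpi_j]\,d\tau\le C\lambda_n\eta_n=o(1)\quad\text{for all }j\le n .
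\end{equation}

\subsection{Propagation to large scales}

Let $\Xi_k$ denote $\sum_{j\ge k}\zeta_j$ in the units of level $k$.

\begin{Proposition}[\bf Cascade]\label{cascade}
There are $\delta>0$ and $\Lambda>1$, depending only on the vortex, with the following property. For each $n_0\le k\le n$ there is $\alpha_k\in\mathbb C$, $0<|\alpha_k|\le\eta_k$, such that
\[
\tau_k:=\sigma^{-1}\log(\delta/|\alpha_k|)\le\lambda_kT_k
\]
and, with $z_k(\tau)=\alpha_ke^{\varkappa\tau}$,
\begin{equation}\label{H}
\cM\big(\Xi_k-\Re(z_k\Phi)\big)\le|z_k|^{3/2}+(\Lambda-1)|z_k|^{1/\sqrt\Lambda}\quad\text{for }0\le\tau\le\tau_k .
\end{equation}
The map $\vartheta_l\mapsto\alpha_k$ is continuous and has winding number one about the origin.
\end{Proposition}

\begin{proof}
We use downward induction on $k$. Constants $C_*$, $\delta'$, $\delta$ and $\Lambda$ are chosen in this order, with $\Lambda-1\le\delta$. The case $k=n$ is treated together with the inductive step, by omitting all terms that refer to level $k+1$.

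\emph{Step 1: the continuity argument.} If $k<n$, put
\[
\kappa=\Lambda\eta_k^{m+2},\qquad \tau^0=\tau_{k+1}/\Lambda,\qquad \epsilon=\frac{\kappa\delta}{\Lambda-1}e^{-\sigma\tau^0}.
\]
If $k=n$, put $\tau^0=0$ and $\epsilon=\eta_n^A$. In both cases $\epsilon\ge e^{-\sigma\lambda_kT_k}$, so $\sn_k\le\eta_k\epsilon$. For $j\le k$ define
\[
e_k=\epsilon\,e^{\sigma\lambda_kt},\qquad e_j=\sn_je^{\sigma\lambda_jt}\quad(j<k),\qquad B_j=\sum_{i=j}^k(\ell_i/\ell_j)^{1/2}e_i .
\]
We work on the interval where $e_k\le\delta'$, which lies in $[0,T_k]$. By \eqref{noise}, $e_j\le\eta_j$ there for $j<k$. The definitions give
\begin{equation}\label{B}
\sum_{j\le k}\lambda_jB_j\le1+2\lambda_ke_k,\qquad
B_i\le\begin{cases}C(\ell_i/\ell_j)^{1/4}B_j,&i<j,\\(\ell_j/\ell_i)^{1/2}B_j,&i>j.\end{cases}
\end{equation}
Let $\|\cdot\|_{[j]}$ be the norm $\|\cdot\|_{(R)}$ in the units of level $j$, with $R=\eta_k^{1/4}\ell_k/\ell_j$. We assume
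\begin{equation}\label{boot2}
\|\zeta_j\|_{[j]}\le C_*B_j\quad\text{for all }j\le k,
\end{equation}
and improve the constant.

In the units of level $j$, equation \eqref{zeta} has the form of Lemma \ref{lin}, with $V=\vu-\bar\vu$ and $G'=-(K*\zeta_j)\cdot\nabla\varpi_j$. We check its hypotheses.
\begin{itemize}
\item The radial vorticities contribute to $V$ a tangential solenoidal field, of size at most $\lambda_j^{-1}(1+|y|^2)$.
\item In the original units, $|\vw|\le C_\beta|x|$ and $|K*\zeta_i|\le CC_*\lambda_iB_i|x|$ for $i\le k$.
\item In the original units, $\omega_{>k}=\sum_{i>k}\omega_i$ induces a velocity at most $C\lambda_{k+1}\ell_{k+1}\le R\ell_j$. Also $\nu\le(R\ell_j)^2$.
\end{itemize}
So we may take
\begin{equation}\label{rate}
\sr=\frac{\sr_0}{\lambda_j}+C[\varpi_j],\qquad \sr_0=C_\beta+CC_*(1+\lambda_ke_k),\qquad\int_0^\tau\sr\le o(1)+CC_*e_k\le1,
\end{equation}
where the last inequality holds if $\delta'$ is small in terms of $C_*$.

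\emph{Step 2: the smaller levels.} After the time $\tau_{k+1}$ we know nothing about the shape of $\omega_{>k}$, but we can bound its moments. In the units of level $k+1$, let $I_N=\int|\omega_{>k}|(1+|y|^2)^{N/2}dy$. In these units $I_0\le C$, and the radial velocity is at most $C+\sr_0|y|/\lambda_{k+1}$. Hence
\[
I_N'\le C(N)\big(I_N^{1-1/N}+\lambda_{k+1}^{-1}\sr_0I_N\big).
\]
By \eqref{H} for $k+1$ we have $I_{2m}(\tau_{k+1})\le C$. From now on $\tau=\lambda_kt$, and we write $\cM_+(\tau)=\cM(\Xi_{k+1})$ and $Q_+(\tau)=Q(\Xi_{k+1})$. We conclude that
\begin{equation}\label{mom}
\cM_+\le\begin{cases}Ce^{\sigma\sqrt\Lambda(\tau-\tau^0)},&\tau\le\tau^0,\\C(1+\tau-\tau^0)^{2m},&\tau\ge\tau^0,\end{cases}
\qquad\kappa\cM_+\le Ce_k,\qquad \kappa\int e^{-\sigma\tau}\cM_+\,d\tau\le C\epsilon .
\end{equation}
The last bound uses \eqref{H} itself for $\tau\le\tau^0$. Starting instead from time zero gives $I_N\le C(N)(1+\lambda_kT_k)^N$ for every $N$.

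We estimate the force $G_j^+=-(K*\omega_{>k})\cdot\nabla\bo_j$ in the units of level $j\le k$. It is negligible for $|y|<\frac14$. For $|y|\ge\frac14$, split $\omega_{>k}$ at the radius $\frac18$. The outer part $f$ satisfies
\[
\|K*f\|_\infty\le C\|f\|_1^{1/3}\|f\|_4^{2/3}\le(\ell_{k+1}/\ell_j)^{3A+1},
\]
by the bound on $I_N$ with a large fixed $N$. In the inner part we may discard the radial vorticity and expand the kernel. By symmetry the radial velocity contains only multipoles of orders $m,2m,\dots$. For a vorticity $f$ the first of them is $\frac1{2\pi}\Re(iQ(f)r^{-m-1}e^{im\varphi})$. Therefore
\begin{equation}\label{Gplus}
\|G_k^+-\kappa\Re(Q_+F)\|_{[k]}\le o(1)\kappa\cM_++\sn_k,\qquad
\|G_j^+\|_{[j]}\le(\ell_k/\ell_j)e_k\quad(j<k).
\end{equation}

\emph{Step 3: proof of \eqref{boot2}.} By \eqref{BS}, the force exerted by $\zeta_i$ on level $j$ is bounded in $\|\cdot\|_{[j]}$ by
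\[
C(\ell_j/\ell_i)^{1/2}(1+[\varpi_j])\|\zeta_i\|_{[i]}\quad(i<j),\qquad C(\ell_i/\ell_j)^{3/4}\|\zeta_i\|_{[i]}\quad(j<i\le k).
\]
By \eqref{B}, the sum of these forces, together with $G_j^+$ if $j<k$, is at most
\[
CC_*\eta_{j-1}^{1/4}(1+[\varpi_j])B_j .
\]
The function $e^{-\sigma\lambda_jt}B_j$ is non-decreasing, and $\eta_{j-1}^{1/4}\lambda_jT_j=o(1)$. So these forces contribute $o(1)B_j$ to \eqref{D2}.

By \eqref{red}, $\int e^{-\sigma s}\|G_j^0\|_{[j]}\,ds\le C_\beta\ell_j^\theta\le\sn_j$. If $j=k=n$, this includes the levels $i>n$. Their contributions to the two terms of $G^0_n$ are at most $C_\beta\ell_n^\theta\lambda_i\ell_i^2/\nu$ and $C_\beta\lambda_i\ell_i$, multiplied by $R^{-1/2}=\eta_n^{-1/8}$.

Finally, $\|\zeta_j(0)\|_{[j]}\le C\sn_j$ for $j<n$, and $\|\zeta_n(0)\|_{[n]}\le C\epsilon$ if $k=n$. Now \eqref{D2}, \eqref{mom} and \eqref{Gplus} give $\|\zeta_j\|_{[j]}\le CB_j$ with $C$ independent of $C_*$. We take $C_*=2C$.

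\emph{Step 4: resonance.} Let $\tau^1=\tau^0+\sigma^{-1}\log\eta_k^{-1}$, so that $e_k\le\eta_k$ for $\tau\le\tau^1$. Define
\[
\alpha_n=\mathsf s_n,\qquad \alpha_k=f_0\kappa\int_0^{\tau^1}e^{-\varkappa\tau}Q_+\,d\tau\quad(k<n).
\]
For $k<n$ put $z^0=z_{k+1}(\tau_{k+1})$, so $|z^0|=\delta$. For $\tau\le\tau^0$, the main term of $Q_+$ is $q_0z^0e^{\varkappa\Lambda(\tau-\tau^0)}$. The errors allowed by \eqref{H}, and the whole contribution of $\tau\ge\tau^0$, have bounded integrals against $e^{-\sigma(\tau-\tau^0)}$. Since $\tau^0\to\infty$ with $n_0$, we get
\begin{equation}\label{res}
\Big|\int_0^{\tau^1}e^{-\varkappa(\tau-\tau^0)}Q_+\,d\tau-\frac{q_0z^0}{\varkappa(\Lambda-1)}\Big|\le C .
\end{equation}
We choose $\Lambda-1$ so small compared with $\delta$ that the main term is more than twice the error. Thus the unknown evolution after $\tau^0$ cannot cancel the signal.

It follows that $C^{-1}\epsilon\le|\alpha_k|\le C\epsilon$. If $\delta\le\delta'/C$, then $[0,\tau_k]$ lies in the interval of Step 1. The number $\alpha_k$ is continuous in $\vartheta_l$. By \eqref{res} it has the winding number of $z^0e^{-\varkappa\tau^0}$. This is the winding number of $\alpha_{k+1}$, because $\tau_{k+1}$ is a continuous real function on the circle.

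\emph{Step 5: proof of \eqref{H}.} We have $\cM(\Xi_k-\zeta_k)\le\kappa\cM_+$. So for $\tau\le\tau^1$ the left-hand side of \eqref{H} is at most $Ce_k=o(1)|z_k|^{1/\sqrt\Lambda}$. For $\tau\ge\tau^1$ we have $\kappa\cM_+=o(1)e_k$. For these times \eqref{D1}, together with \eqref{rate}--\eqref{Gplus} and Step 3, gives
\[
|\Pi(\zeta_k)-z_k|+\|\zeta_k^\perp\|_{[k]}\le o(1)e_k+Ce_k^2 .
\]
Here we used $\tau^1-\tau^0\to\infty$ and $\sigma_-<\sigma$. This proves \eqref{H} if $\delta$ is small.
\end{proof}

\subsection{Measuring the phase}

The numbers $\alpha_k$ depend on the decomposition of $\omega$. We need a quantity that passes to the limit. Let $\chi$ be a radial cut-off, equal to $1$ for $|y|\le2$ and to $0$ for $|y|\ge3$. In the variables \eqref{dil} and the units of level $k$, set
\[
O_k[\vr,\vu]=\int_0^{\lambda_k\bar T_k}e^{-\varkappa\tau/\Lambda}\,Q(\chi\omega)\,d\tau .
\]
This functional does not depend on $\nu$. In the original variables it involves only $t\le2\bar T_k$ and $|x|\le5\ell_k$. Integration by parts shows that it is continuous under uniform convergence of $(\vr,\vu)$.

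\begin{Lemma}\label{phase}
For $n_0\le k\le n$ we have $|O_k|\ge\eta_k^{2A}$. As $\vartheta_l$ runs over the circle, $\arg O_k$ takes every value.
\end{Lemma}

\begin{proof}
Let $\tau\le\tau_k$. By \eqref{B} and \eqref{boot2}, the functions $\omega_*$ and $\sum_{j<k}\zeta_j$ are $o(1)|z_k|$ on $|y|\le3$. Radial functions do not contribute to $Q(\chi\,\cdot)$. So $|Q(\chi\omega)-q_0z_k|$ is at most twice the right-hand side of \eqref{H}.

For $\tau\ge\tau_k$ we have $|Q(\chi\omega)|\le C$, since $\sum_{j\ge k}\omega_j$ is bounded in $L^1$ and the rest of $\omega$ in $L^\infty$. As in \eqref{res},
\[
\Big|e^{\varkappa\tau_k/\Lambda}O_k-\frac{\Lambda q_0z_k(\tau_k)}{\varkappa(\Lambda-1)}\Big|\le C .
\]
We may assume that $\Lambda$ was chosen so that the main term exceeds $2C+2$. Then the lower bound holds, and $O_k$ has winding number one.
\end{proof}

\section{Adjusting the phases}\label{fin}

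We now prove Theorem \ref{main}. Write $x_h=(x_1,x_2)$. If $d=3$, planar fields are extended independently of $x_3$, with zero third component.

\emph{The data.} For a small $R_0>0$, modify $(\vr_0,\vu_0)$ by less than $\ep/2$ in $L^q$, to obtain smooth data $(\vr^{\rm out}_0,\vu^{\rm out}_0)$ with positive density that equal $(1,0)$ for $|x_h|\le4R_0$. Set
\[
\vr_{0,\ep}=\vr_0^{\rm out},\qquad \vu_{0,\ep}=\vu_0^{\rm out}+\vv(x_h).
\]
The time $T$ below does not depend on $n_0$. We take $n_0$ so large that Section \ref{casc} applies, $2\bar T_{n_0}\le T$, $5\ell_{n_0}\le R_0$ and $\|\vv\|_{L^q}<\ep/2$.

Fix a sequence of pairs $(k_l,\phi_l)$, $k_l\ge n_0$, such that $\{\phi_l:k_l=k\}$ is dense in the circle for every $k\ge n_0$. Choose $n_l\ge k_l$ and $\vartheta_l$ inductively. By Lemma \ref{phase} we can arrange that the planar solution with viscosity $\nu_l$ and data $(1,\vv^l)$ satisfies
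\begin{equation}\label{target}
\arg O_{k_l}=\phi_l .
\end{equation}
Later choices do not change $\vv^l$.

\emph{Gluing.} Let $\nu=\nu_l$. By the usual $H^k$ estimates, the smooth solution of \eqref{NS} with data $(\vr^{\rm out}_0,\vu_0^{\rm out})$ exists, and is bounded with its derivatives, on a time interval independent of $\nu$.

For this solution and for the planar one, let $\tilde e=e-P'(1)(\vr-1)\simeq|\vu|^2+|\vr-1|^2$. Then
\[
\partial_t\tilde e+\Div\big((\tilde e+p(\vr)-p(1))\vu-\nu\mathbb S\vu\big)+\nu\mathbb S:\nabla\vu=0,\qquad|\mathbb S|^2\le C\,\mathbb S:\nabla\vu .
\]
Let $\psi$ be the distance to the support of $\tilde e(0)$, truncated at $R_0$. For a large constant $c_1$ independent of $\nu$, the integral
\[
\int\tilde e\,\exp\big((\psi-c_1t)/\sqrt\nu\big)\,dx
\]
is non-increasing. We take $T\le R_0/(2c_1)$. Then both solutions differ from $(1,0)$ by $O(e^{-c/\sqrt\nu})$, for some $c>0$, in $L^2$ on $2R_0\le|x_h|\le3R_0$. By interpolation with \eqref{Ab}, the same holds in $C^2$.

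Join the two solutions by a cut-off in this region. The resulting smooth pair $(\tilde\vr^l,\tilde\vu^l)$ solves \eqref{NS} on $\Td$ up to errors $O(e^{-c/\sqrt\nu})$ in $L^\infty$.

\emph{Comparison with weak solutions.} Let $(\vr,\vu)$ be any finite energy weak solution with viscosity $\nu_l$ and data $(\vr_{0,\ep},\vu_{0,\ep})$. Omitting the index $l$, let
\[
\mathcal E=\int_{\Td}\Big(\frac12\vr|\vu-\tilde\vu|^2+P(\vr)-P'(\tilde\vr)(\vr-\tilde\vr)-P(\tilde\vr)\Big)dx .
\]
Every finite energy weak solution satisfies the relative energy inequality of Feireisl, Jin and Novotn\'y \cite{FJN}, for every smooth test pair with positive density. Inserting the equations for $(\tilde\vr,\tilde\vu)$, as in their proof of weak--strong uniqueness, gives
\begin{multline*}
\mathcal E(t)+\nu\int_0^t\|\nabla(\vu-\tilde\vu)\|_2^2\le\mathcal E(0)+Ce^{-c/\sqrt\nu}\\
+C\int_0^t\|\nabla\tilde\vu\|_\infty\mathcal E+C\nu\int_0^t\!\!\int_{\Td}|\vr-\tilde\vr|\,|\nabla^2\tilde\vu|\,|\vu-\tilde\vu| .
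\end{multline*}
On $\{\vr\ge\tilde\vr/2\}$ the last space integral is at most $C\|\nabla^2\tilde\vu\|_\infty\mathcal E$. The complement has measure at most $C\mathcal E$, so there it is at most $C\|\nabla^2\tilde\vu\|_4\,\mathcal E^{1/2}\|\vu-\tilde\vu\|_4$. Since the mass is fixed and $\vr$ is bounded in $L^\gamma$, the Poincar\'e inequality gives
\[
\|\vu-\tilde\vu\|_4^2\le C\big(\|\nabla(\vu-\tilde\vu)\|_2^2+\mathcal E\big).
\]
Finally, $\mathcal E(0)\le C\|\vv-\vv^l\|_2^2\le\ell_{\bar n_l}\le\exp(-cL^{3\beta})$. Gronwall's lemma and \eqref{Ac} yield
\begin{equation}\label{close}
\operatorname*{ess\,sup}_{[0,T]}\mathcal E\le C\exp(CL^{2\beta}-cL^{3\beta})\to0\quad\text{as }l\to\infty .
\end{equation}

\emph{Passage to the limit.} By \eqref{Aa}, \eqref{Ac} and the equations, the sequence $(\tilde\vr^l,\tilde\vu^l)$ is bounded and equicontinuous on $[0,T]\times\Td$. Let $\mathcal F$ be the set of its accumulation points. By \eqref{close}, each of them is a viscosity limit. It solves the Euler system with the regularity stated in (i), so equality in \eqref{ent} follows from the chain rule.

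Given $\tau>0$, take $k\ge n_0$ with $2\bar T_k\le\tau$. For each angle $\phi$ there is a subsequence with $k_l=k$ and $\phi_l\to\phi$. By \eqref{target} and Lemma \ref{phase}, it has an accumulation point with $O_k\ne0$ and $\arg O_k=\phi$. Different angles give solutions that differ on $[0,\tau]$. This proves (ii) and completes the proof of Theorem \ref{main}. \qed

\section{Concluding remarks}

By \eqref{Aa}, the velocities in $\mathcal F$ have the spatial modulus of continuity $r\log^\beta(1/r)$. They cannot be Lipschitz. If the Euler system has a Lipschitz solution with positive density, the relative energy method shows that all viscous solutions converge to it, cf.\ Sueur \cite{Su}. We have not tried to optimize $\beta$.

Like the result of \cite{CF}, Theorem \ref{main} is local in time, and $T$ depends on $\ep$. The phases in \eqref{data} are chosen for a given pressure law and a given ratio $\varsigma$ of the viscosities. The theorem does not decide whether the vanishing viscosity limit can fail for smooth data after the first singularity.

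\end{document}
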